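\documentclass[reqno,10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\be}{\mathbf e_1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}

\title[Inelastic collisions for the ZK equation]{Inelasticity and exact size of the defect in the collision of two solitary waves for the Zakharov--Kuznetsov equation}
\author{Claude}
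\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the solution of the Zakharov--Kuznetsov equation in dimension $2$ or $3$ which behaves at $t=-\infty$ as a sum of two solitary waves. We prove that the collision is inelastic for all distinct speeds and all transverse offsets.

When the speeds are $1\pm\mu$ with $\mu$ small, we compute the emitted radiation and the change of the speeds to leading order, with explicit constants. This is done for all offsets up to $(2-\delta)|\ln\mu|$, a range in which the constant $2$ is optimal. For offsets smaller than $\mu$, Pilod and Valet proved that the radiation is $O(\mu^{3/2})$ and that the speeds change by $O(\mu^2)$. We show that the true orders are $\mu^{5/2}|\ln\mu|$ and $\mu^4|\ln\mu|^2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Zakharov--Kuznetsov equation}
Let $d=2$ or $3$, and write $\bx=(x,\by)\in\R\times\R^{d-1}$. The Zakharov--Kuznetsov (ZK) equation
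\begin{equation}\label{ZK}
\partial_tu+\partial_x(\Delta u+u^2)=0
\end{equation}
is a model for ion-acoustic waves in a magnetized plasma. It is globally well-posed in $H^1(\R^d)$, with persistence of higher regularity \cite{Fam,HK}. Its flow conserves
\[
M(u)=\int u^2\qquad\text{and}\qquad \mathcal E(u)=\int\Big(|\nabla u|^2-\frac23u^3\Big).
\]

\subsection{Solitary waves}
Let $Q$ be the positive radial solution of $-\Delta Q+Q=Q^2$, and let $Q_c=cQ(\sqrt c\,\cdot)$. Then $Q_c(\bx-ct\be)$ solves \eqref{ZK}. As $r\to\infty$, we have $Q(r)\sim Cr^{-(d-1)/2}e^{-r}$, $Q'\sim-Q$ and $Q''\sim Q$ (see \cite{GNN} and \cite[Appendix B]{PV}). Moreover $|\partial^\alpha Q|\lesssim Q$, and
\begin{equation}\label{Qshift}
Q(\bx+X)\lesssim Q(X)\la\bx\ra^{\frac{d-1}2}e^{|\bx|},\qquad Q(\bx)Q(\bx+X)\lesssim Q(X).
\end{equation}
Set $\Lambda Q=\partial_cQ_c|_{c=1}$ and $L=1-\Delta-2Q$. Then $L\Lambda Q=-Q$, the kernel of $L$ is spanned by $\nabla Q$, and $L$ is coercive in $H^1$ on $\{Q,\nabla Q\}^\perp$ \cite{Kwo,Wei}.

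Given $0<c_1<c_2$ and $Y_1,Y_2\in\R^d$, Valet \cite{Val} proved that there is a unique solution of \eqref{ZK} such that
\begin{equation}\label{in}
\lim_{t\to-\infty}\Big\|u(t)-\sum_{j=1}^2Q_{c_j}(\cdot-c_jt\be-Y_j)\Big\|_{H^1}=0 .
\end{equation}
He also proved that this solution is smooth and that the convergence holds at an exponential rate in every $H^n$.

\subsection{Collision phenomena}
Collisions of KdV solitons are elastic. For the quartic gKdV equation, Martel and Merle proved inelasticity when one wave is small \cite{MMa}, when the speeds are nearly equal \cite{MMb}, and in an explicit range of speeds \cite{MMc}. For speeds $1\pm\mu$, building on work of Mizumachi \cite{Miz}, they showed in \cite{MMb} that the $H^1$ norm of the radiation lies between $c\mu^3$ and $C\mu^2|\ln\mu|^{1/2}$.

For ZK, inelasticity was observed numerically in \cite{KRS2,KRS3}. The closest earlier work is that of Pilod and Valet \cite{PV}, who treated speeds $1\pm\mu$ and a transverse offset smaller than $\mu$. They proved that the waves exchange their sizes without crossing, that the remainder is $O(\mu^{3/2})$ in $H^1$ for all times, and that the outgoing speeds $1+\mu_1^+$ and $1+\mu_2^+$ satisfy
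\begin{equation}\label{PVbound}
0\le\mu_1^+-\mu\le C\mu^2,\qquad 0\le-\mu_2^+-\mu\le C\mu^2 .
\end{equation}
They left inelasticity for future work. To our knowledge, it has not been proved for ZK in any regime.

\subsection{Statement of the results}
By scaling, translations and a change of frame, \eqref{in} reduces to the following problem, where $0<\mu<1$ and $\omega_0\in\R^{d-1}$:
\begin{gather}
\partial_tv+\partial_x(\Delta v-v+v^2)=0,\label{sym}\\
\lim_{t\to-\infty}\Big\|v(t)-\sum_{j=1}^2Q_{1+\mu_j^0}(\cdot-X_j^0(t))\Big\|_{H^1}=0,\qquad \mu_2^0=-\mu_1^0=\mu,\quad X_1^0=-X_2^0=\Big(-\mu t,\frac{\omega_0}2\Big).\label{insym}
\end{gather}
We write $\ell=|\ln\mu|$ and $\bar f(\by)=\int_\R f(x,\by)\,dx$, and we set
\begin{gather*}
q_0=\la\Lambda Q,Q\ra=\Big(1-\frac d4\Big)M(Q),\qquad q_1=\|\partial_{y_1}\bar Q\|_{L^2}^2,\qquad U(X)=\int Q(\cdot+X)Q^2,\\
\varphi=\overline{\Lambda Q},\qquad \psi=\varphi+2(1-\Delta_\by)^{-1}\varphi .
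\end{gather*}
Since $\varphi(0)=\frac12\bar Q(0)>0$, neither $\varphi$ nor $\psi$ is zero. For $|\omega_0|<2\ell$, define $\vartheta\in[0,\frac\pi2)$ by $\sin\vartheta=|\omega_0|/(2\ell)$, and define $D>0$ by
\begin{equation}\label{D}
D^2=\frac43\mu^3\cos\vartheta\Big(\|\varphi(\cdot-\omega_0)-\varphi\|_{L^2}^2+\frac{8q_0^2}{q_1}\tan^2\vartheta\Big)+\frac{16}{15}\|\psi\|_{L^2}^2\,\mu^5\ell^2 .
\end{equation}
For fixed $\delta>0$ and $|\omega_0|\le(2-\delta)\ell$, we have
\[
D\asymp\mu^{3/2}\rho,\qquad\text{where}\quad\rho=\min(1,|\omega_0|)+\mu\ell .
\]

\begin{theo}[Exact size of the defect]\label{T1}
Let $0<\delta<1$. For $\mu$ small enough and $|\omega_0|\le(2-\delta)\ell$, let $v$ solve \eqref{sym}--\eqref{insym}. There exist $C^1$ functions $\mu_j$ and $X_j=(z_j,\omega_j)$ on $\R$ such that $\eta=v-\sum_jQ_{1+\mu_j}(\cdot-X_j)$ has the following properties.

\emph{(i)} We have
\[
\sup_t\|\eta(t)\|_{H^1}\asymp D+\mu^2\ell^{1/2},\qquad \inf_t\,(z_1-z_2)=(2\cos\vartheta+o(1))\ell .
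\]
For all $t$ and $j=1,2$,
\[
|\dot z_j-\mu_j|+|\dot\omega_j|\lesssim D+\mu^2\ell^{1/2},\qquad |q_0\mu_j^2+U(X_1-X_2)-q_0\mu^2|\le\mu^3\ell^C .
\]

\emph{(ii)} As $t\to+\infty$, $\mu_j(t)$ has a limit $\mu_j^+$ and $\|\eta(t)\|_{H^1(x>-\frac{99}{100}t)}\to0$. Both the lower and the upper limit of $\|\eta(t)\|_{H^1}$ equal $(1+o(1))D$, and
\[
\mu_1^+-\mu=(1+o(1))\frac{D^2}{4q_0\mu},\qquad -\mu_2^+-\mu=(1+o(1))\frac{D^2}{4q_0\mu}.
\]
The constants depend only on $\delta$, and $o(1)\to0$ as $\mu\to0$, uniformly in $\omega_0$.
\end{theo}

\begin{rema}
In the regime $|\omega_0|<\mu$ of \cite{PV}, the maximal size of $\eta$ is $\mu^2\ell^{1/2}$ and its final size is $\mu^{5/2}\ell$. The bounds \eqref{PVbound} become
\[
\mu_1^+-\mu\;\sim\;-\mu_2^+-\mu\;\sim\;\frac{4\|\psi\|_{L^2}^2}{15q_0}\,\mu^4|\ln\mu|^2 .
\]
On the other hand, $D^2\ge c\,\delta^{-1/2}\mu^3$ when $|\omega_0|=(2-\delta)\ell$, with $c$ independent of $\delta$. Hence \eqref{PVbound} cannot hold for all offsets with a single constant.
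\end{rema}

The constant $2$ in the range of offsets is optimal: beyond it, the waves pass each other.

\begin{propo}\label{Pcross}
Let $0<\delta<1$, let $\mu$ be small enough and let $|\omega_0|\ge(2+\delta)\ell$. There is a time $t_1$ such that $v$ has a decomposition as above on $(-\infty,t_1]$, with $\|\eta\|_{H^1}+\sum_j|\mu_j-\mu_j^0|\le\mu^{1+\delta/2}$ and $z_1(t_1)<z_2(t_1)$.
\end{propo}

Our second theorem has no smallness assumption.

\begin{theo}[All collisions are inelastic]\label{T2}
Let $0<c_1<c_2$ and $Y_1,Y_2\in\R^d$ be arbitrary, and let $u$ solve \eqref{ZK} and \eqref{in}. Then:

\emph{(i)} $\int u^2(t)e^{-\sigma x}\,d\bx=+\infty$ for every $t\in\R$ and every $\sigma>0$;

\emph{(ii)} $\limsup_{t\to+\infty}\|u(t)\|_{L^2(x<\beta t)}>0$ for every $\beta>0$.
\end{theo}

By (ii), $u$ is not asymptotic at $+\infty$, even in $L^2$, to any finite sum of solitary waves. In particular ZK has no pure two-soliton. We do not describe the solution in the transition window $|\omega_0|=(2+o(1))\ell$, where only Theorem \ref{T2} applies, and we do not treat three or more incoming waves.

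\subsection{Strategy of the proofs}
The proof of Theorem \ref{T1} follows the scheme of \cite{MMb,PV}: approximate solution, modulation, energy estimate and bootstrap. The first-order plateau between the waves already appears in those papers.

\smallskip\noindent\emph{Step 1: the approximate solution.} We do not expand $Q$ at infinity. We invert an exact two-wave operator, and we let the linear flow transport the tails created by this inversion. They are controlled in exponentially weighted spaces, as in \cite{Kato,PW}.

\smallskip\noindent\emph{Step 2: the radiation.} Seen from far away, the tails come from a source $G(t,\by)$ carried by the hyperplane $x=0$. We compute $G$ to leading order. The change of variables behind the local smoothing identity of \cite{KPV} shows that the $H^1$ norm of the radiation is asymptotically $\|G\|_{L^2_{t,\by}}$. After the collision we use monotonicity formulas in the manner of \cite{MMT,MMb,CMPS}.

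\smallskip\noindent\emph{Step 3: arbitrary speeds.} As in \cite{MMc}, we contradict the exponential decay on the left which an elastic collision would impose. For gKdV, multi-solitons are known to decay rapidly on that side \cite{CF}. The mechanism here is specific to $d\ge2$. The fast wave scatters the tail of the slow one into all transverse frequencies, and exponential decay forces the scattering amplitude to vanish at high frequencies. We continue this amplitude analytically to a complex resonance, where it has a pole. This is reminiscent of the resonance obstructions to integrability of Zakharov and Schulman \cite{ZS}.

\smallskip
Sections \ref{S2}--\ref{S5} prove Theorem \ref{T1} and Proposition \ref{Pcross}. Section \ref{S6} proves Theorem \ref{T2} and uses only Section \ref{S2}.

\subsection*{Notations}
We write $A=1-\Delta$, $A_\by=1-\Delta_\by$ and $\|f\|_{H^1}^2=\la Af,f\ra$. The relation $a\asymp b$ means $a\lesssim b\lesssim a$.

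\section{Decomposition of a solution close to two solitary waves}\label{S2}

\subsection{Modulation}
For $\Gamma=(\mu_j,X_j)_{j=1,2}$ with $X_j=(z_j,\omega_j)$, set $X=(z,\omega)=X_1-X_2$, $r=|X|$ and
\[
R_j=Q_{1+\mu_j}(\cdot-X_j),\quad \Lambda R_j=\partial_{\mu_j}R_j,\quad R=R_1+R_2,\quad \cL=A-2R .
\]
Then
\begin{equation}\label{ker}
\cL\nabla R_j=-(\mu_j+2R_{3-j})\nabla R_j,\qquad \cL\Lambda R_j=-R_j-(\mu_j+2R_{3-j})\Lambda R_j .
\end{equation}
For $p=(p_1,p_2)$ with $p_j=(p_j^0,p_j^1,p_j^\perp)\in\R\times\R\times\R^{d-1}$, let
\[
\cM_jp_j=p_j^0\Lambda R_j+p_j^1\partial_xR_j+p_j^\perp\cdot\nabla_\by R_j,\qquad \cO_jf=(\la f,R_j\ra,\la f,\nabla R_j\ra).
\]
We put $\cM p=\cM_1p_1+\cM_2p_2$ and $\cO=(\cO_1,\cO_2)$. The interaction is measured by
\[
\iota=\sum_j\big\|R_{3-j}(R_j+|\Lambda R_j|)\big\|_{L^1\cap L^2}.
\]

In this section, $1+\mu_j$ stays in a fixed compact subset of $(0,2)$ and $r$ is large. As long as $v$ is close to such a sum in $H^1$, the implicit function theorem gives a locally unique $C^1$ function $\Gamma(t)$ such that $\eta=v-R$ satisfies $\cO\eta=0$ (see \cite{MMT,PV2}). With $m_j=(\dot\mu_j,\mu_j\be-\dot X_j)$, equation \eqref{sym} reads
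\begin{equation}\label{eta}
\partial_t\eta-\partial_x\cL\eta+\partial_x(2R_1R_2+\eta^2)+\cM m=0 .
\end{equation}

\begin{lemm}\label{Lmod}
We have $|m|\lesssim\|\eta\|_{H^1}+\|R_1R_2\|_{L^2}$ and
\[
\big|\dot\mu_j\la\Lambda R_j,R_j\ra-\la R_{3-j},\partial_x(R_j^2)\ra\big|\lesssim\|\eta\|_{H^1}^2+\iota^2 .
\]
\end{lemm}

\begin{proof}
The matrix $\cO\cM$ is a small perturbation of an invertible diagonal matrix. Differentiating $\cO\eta=0$ gives $|m|\lesssim(1+|m|)\|\eta\|_{H^1}+\|R_1R_2\|_{L^2}$, which proves the first bound. For the second, differentiate $\la\eta,R_j\ra=0$. By \eqref{ker} and $\cO\eta=0$, we have $\la\eta,\cL\partial_xR_j\ra=O(\iota\|\eta\|_{L^2})$ and $\la\eta,\partial_tR_j\ra=\dot\mu_j\la\eta,\Lambda R_j\ra$. Finally, $\la\cM_{3-j}m_{3-j},R_j\ra=O(\iota|m|)$.
\end{proof}

\subsection{Energy estimates}
Let $W(t)\in H^\infty$ and $p(t)\in\R^{2d+2}$ be given, with $\|W\|_{H^1}+\|\partial_tW\|_{L^2}$ small. Set $\epsilon=\eta-W$ and
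\begin{gather*}
E=\partial_tW-\partial_x\cL W+\partial_x(2R_1R_2+W^2)+\cM p,\qquad \mathsf e=\|E\|_{H^1}+|\cO W|+\Big|\frac d{dt}\cO W\Big|,\\
\mathsf a=\frac{|\mu_1-\mu_2|}r+\iota+|m|+\|\epsilon\|_{H^1}+\|W\|_{H^1}+\|\partial_tW\|_{L^2}.
\end{gather*}

\begin{propo}\label{Pen}
We have $|m-p|\lesssim\|\epsilon\|_{H^1}+\mathsf e$. Moreover, for $\tau\le t$,
\[
\|\epsilon(t)\|_{H^1}\lesssim e^{C\int_\tau^t\mathsf a}\|\epsilon(\tau)\|_{H^1}+\int_\tau^te^{C\int_{t'}^t\mathsf a}\,\mathsf e(t')\,dt' .
\]
\end{propo}

\begin{proof}
With $V=R+W$ and $N=A\epsilon-2V\epsilon-\epsilon^2$, we have
\[
\partial_t\epsilon=\partial_xN-\cM(m-p)-E .
\]
The first bound follows by differentiating $\cO\epsilon=-\cO W$, since $|m|\lesssim1$.

Let $\chi$ be a smooth cut-off equal to $1$ on $[0,\frac13]$ and to $0$ on $[\frac23,\infty)$. Set $\phi=\mu_2+(\mu_1-\mu_2)\chi(|\bx-X_1|/r)$. Then $\phi=\mu_j$ on the ball $B(X_j,r/3)$, and $|\partial_t\phi|+|\nabla\phi|+|\nabla^2\phi|\lesssim\mathsf a$. Define
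\[
\mathcal F=\int\Big(|\nabla\epsilon|^2+(1+\phi)\epsilon^2-2V\epsilon^2-\frac23\epsilon^3\Big).
\]
By the localized coercivity of $L$, the quantity $\mathcal N^2=\mathcal F+C_0|\cO\epsilon|^2$ is equivalent to $\|\epsilon\|_{H^1}^2$ for $C_0$ large. Since $\la N,\partial_xN\ra=0$, integrations by parts give
\[
\dot{\mathcal F}=-2\int(\partial_tV+\phi\,\partial_xV)\epsilon^2-2\la N+\phi\epsilon,\cM(m-p)+E\ra+O(\mathsf a\|\epsilon\|_{H^1}^2).
\]
We have $\partial_tR+\phi\,\partial_xR=\cM m+\sum_j(\phi-\mu_j)\partial_xR_j$, so the first term is $O(\mathsf a\|\epsilon\|_{H^1}^2)$. By \eqref{ker},
\[
|\la N+\phi\epsilon,\cM(m-p)\ra|\lesssim(\|\epsilon\|_{H^1}+\mathsf e)(\mathsf a\|\epsilon\|_{H^1}+|\cO\epsilon|),
\]
and $|\cO\epsilon|\lesssim\min(\mathsf e,\|\epsilon\|_{H^1})$. Therefore $|\frac d{dt}\mathcal N^2|\lesssim\mathsf a\,\mathcal N^2+\mathsf e\,\mathcal N$, and Gronwall's lemma concludes.
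\end{proof}

\subsection{Large negative times}
Let $\Gamma^0(t)$ denote the parameters in \eqref{insym}.

\begin{propo}\label{Pin}
Let $\mu_*<1$. There exist $C$ and $K_*$ such that, for $0<\mu\le\mu_*$ and any $\omega_0$, the decomposition exists for $t\le-K_*\ell/\mu$ and satisfies
\[
\|\eta\|_{H^1}+|m|+|\Gamma-\Gamma^0|\le C\mu^{-C}\theta(t),\qquad \theta(t)=Q_{1-\mu}(2\mu t\be).
\]
\end{propo}

\begin{proof}
By \cite{Val}, $\|\eta\|_{H^1}+|\Gamma-\Gamma^0|$ decays exponentially at $-\infty$. We work on the maximal interval $(-\infty,t^*]$, with $t^*\le-K_*\ell/\mu$, on which this quantity is at most $t^{-2}$. There $\mu_2-\mu_1\ge\mu$ and $Q_{1+\mu_1}(X)\lesssim\theta$. By \eqref{Qshift},
\[
\|R_1R_2\|_{H^2}\lesssim\mu^{-C}\theta,\qquad\iota\lesssim\mu^{-C}|t|\theta .
\]
Apply Proposition \ref{Pen} with $W=0$ and $p=0$. For $K_*$ large, we have $\mathsf a\lesssim1/|t|$ and $\mathsf e\lesssim\mu^{-C}\theta$. Letting $\tau\to-\infty$, we get
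\[
\|\eta(t)\|_{H^1}\lesssim\mu^{-C}\int_{-\infty}^t(t'/t)^C\theta(t')\,dt'\lesssim\mu^{-C-1}\theta(t).
\]
Lemma \ref{Lmod} gives the same bound for $m$. Two integrations give it for $\Gamma-\Gamma^0$, with a larger $C$. For $K_*$ large this strictly improves the bound $t^{-2}$.
\end{proof}

\section{Construction of the approximate solution}\label{S3}

Until the end of Section \ref{S5}, $\delta$ is fixed and $\mu$ is small. We fix a large constant $K\ge200$ and set $t_1=-t_0=K\ell/\mu$, so that
\begin{equation}\label{t0}
\|\eta\|_{H^1}+|m|+|\Gamma-\Gamma^0|\le\mu^{10}\qquad\text{for }t\le t_0 .
\end{equation}
Constants may depend on $\delta$ and $K$. We write $O^*(\alpha)$ for a quantity bounded by $C\ell^C\alpha$. Except in the proof of Proposition \ref{Pcross}, we assume $|\omega_0|\le(2-\delta)\ell$.

In this section $\Gamma$ is a free parameter in the convex set
\[
\cP=\{|\mu_j|\le2\mu,\ |X_j|\le5K\ell,\ z\ge\delta\ell/2\}.
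\]
We put
\[
F=Q(X),\qquad s=\frac{\mu_1-\mu_2}2,\qquad\gamma=-\frac{\partial_zU(X)}{q_0}.
\]
For a function $f$ of $\Gamma$, we write $f'=\mu_1\partial_{z_1}f+\mu_2\partial_{z_2}f$. By \eqref{Qshift} and dominated convergence, the radial function $U$ satisfies $U\sim CQ$, $\partial_rU\sim-U$ and $\partial_r^2U\sim U$ at infinity. Hence, on $\cP$,
\begin{equation}\label{gam}
\gamma=(1+o(1))\frac{zU}{rq_0}\asymp F,\qquad\text{and}\qquad \partial_z\gamma=-(1+o(1))\gamma\quad\text{if }|\omega|\le1 .
\end{equation}

\subsection{Inversion of the two-wave operator}
Let $If=\int_x^{+\infty}f\,dx'$ and $J=A^{-1}I$, so that $-\partial_xAJ=\mathrm{Id}$ and $J\partial_x=-A^{-1}$. We use the spaces
\[
\cX=L^1_xL^2_\by,\qquad\cY^n=\{f:\cosh(x/\ell)f\in H^n\},\qquad\cZ^n=\{f:e^{x/\ell}f\in H^n\}.
\]
A bound ``in $\cY$'' or ``in $\cZ$'' is a bound in $\cY^n$ or $\cZ^n$ for every $n$. The operator $J$ maps $\cZ^n$ to $\cZ^{n+2}$ with norm $O(\ell)$. Multiplication by $R_j$ is bounded from $\cZ^n$ to $\cY^n$. Since $I$ maps $\cX$ to $L^\infty_xL^2_\by$, we also have
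\begin{equation}\label{JX}
\|\la x-x_0\ra^{-1}Jg\|_{H^2}\lesssim\|g\|_\cX\qquad\text{uniformly in }x_0 .
\end{equation}
By parity in $x-z_j$,
\begin{equation}\label{self}
\la I\cM_jp_j,\partial_xR_j\ra=p_j^0\la\Lambda R_j,R_j\ra,\qquad \la I\cM_jp_j,\nabla_\by R_j\ra=\tfrac12\la\overline{\cM_jp_j},\nabla\bar R_j\ra .
\end{equation}
On $\cX\times\R^{2d+2}$, define
\[
\cT(g,p)=\big(g+2\partial_x(RJg)+\cM p,\ \cO Jg\big).
\]

\begin{lemm}\label{Linv}
For $\Gamma\in\cP$, $\cT$ is invertible. The inverse and its derivatives in $\Gamma$ are bounded uniformly in $\mu$ and $\Gamma$.
\end{lemm}

\begin{proof}
\emph{One wave.} Replace $R$ by $Q$, and let $(f,q)$ be given. We look for $w=Jg$ in the form $w=J(f-\cM p)+\tilde w$, where
\[
L\tilde w=2QJ(f-\cM p).
\]
Since $2Q\nabla Q=A\nabla Q$, this equation has a solution in $H^2$ if and only if $\la I(f-\cM p),\nabla Q\ra=0$. By \eqref{self}, this condition reads $(q_0p^0,\frac12q_1p^\perp)=\la If,\nabla Q\ra$, and it fixes $p^0$ and $p^\perp$.

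The choice of $p^1$ and the kernel of $L$ allow us to add to $w$ any combination of $\Lambda Q$ and $\nabla Q$. We use this freedom to impose $\cO w=q$. Then $g=f+h$, with $h=-2\partial_x(Qw)-\cM p$, satisfies $Jg=w$ and solves the problem. It depends linearly on $(f,q)$, and by \eqref{JX},
\[
\|e^{|\bx|/2}h\|_{L^2}+|p|\lesssim\|f\|_\cX+|q| .
\]

\emph{Two waves.} Assume first that $\mu_1=\mu_2=0$, and let $(f,q^{(1)},q^{(2)})$ be given. Solve around $X_1$ with data $(f,q^{(1)})$, which gives $f+h_1$ and $p_1$. Then solve around $X_2$ with data $(f+h_1,q^{(2)})$, which gives $g=f+h_1+h_2$ and $p_2$. We obtain
\[
\cT(g,p)=\big(f+2\partial_x(R_1Jh_2),\ q^{(1)}+\cO_1Jh_2,\ q^{(2)}\big).
\]
Since $\|e^{(x-z_2)/4}Jh_2\|_{H^2}\lesssim\|e^{|\bx-X_2|/2}h_2\|_{L^2}$, the two error terms have relative size $O(e^{-z/4})$. Restoring the $\mu_j$ changes $\cT$ by $O(\mu)$ in norm. A Neumann series thus gives a uniformly bounded right inverse.

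By \eqref{JX} and Rellich's theorem, $\cT-\mathrm{Id}$ is compact. So $\cT$, being onto, is invertible. Its derivatives in $\Gamma$ are uniformly bounded, and so are those of $\cT^{-1}$.
\end{proof}

\subsection{The profiles}
We define
\begin{align*}
(g,p)&=\cT^{-1}\big(-2\partial_x(R_1R_2),0\big),&V_1&=Jg,\\
(\tilde g,\tilde p)&=\cT^{-1}\big(2\partial_x(RJV_1'),\cO JV_1'\big),&V_2&=J\tilde g-JV_1' .
\end{align*}
Then $\cO V_1=\cO V_2=0$ and
\begin{align}
&g=-\partial_xAV_1,&&g+2\partial_x(RV_1+R_1R_2)+\cM p=0,\label{eq1}\\
&\tilde g=V_1'-\partial_xAV_2,&&\tilde g+2\partial_x(RV_2)+\cM\tilde p=0.\label{eq2}
\end{align}

\begin{lemm}\label{Lprof}
The following estimates hold on $\cP$.

\emph{(i)} The quantities $p$, $g$ (in $\cY$) and $V_1$ (in $\cZ$) are $O^*(F)$, together with all their derivatives in $\Gamma$. Each of $\tilde p,\tilde g,V_2$ has the form $\mu_1f_1+\mu_2f_2$, where $f_1,f_2$ satisfy the corresponding bounds.

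\emph{(ii)} $|p|+\|RV_1\|_{\cX\cap L^2}\lesssim F$ and $|p'|+\|(RV_1)'\|_\cX\lesssim\mu F$.

\emph{(iii)} $\|R_1R_2\|_{L^2}\lesssim\ell^{1/4}F$. If $|\omega|\le1$, then $\|(R_1R_2)'\|_\cX\lesssim\mu\ell^{3/4}F$.
\end{lemm}

\begin{proof}
The spatial derivatives of $R_j$ are bounded by $CQ_{1-2\mu}(\cdot-X_j)$, and $Q_{1-2\mu}(X)\asymp F$. Derivatives in $\mu_j$ only add polynomial factors. Hence $R_1R_2$ and its derivatives in $\Gamma$ are $O^*(F)$ in $\cY$. Lemma \ref{Linv} gives the bounds on $(g,p)$ in $\cX\times\R^{2d+2}$. The second identity in \eqref{eq1} and \eqref{JX} then give them in $\cY^1$, and in $\cY^n$ by induction. The same argument applies to $(\tilde g,\tilde p)$. This proves (i).

For (ii), let $V_0=2A^{-1}(R_1R_2)$. By \eqref{Qshift}, $V_0$ and $\partial_{z_j}V_0$ are $O(F)$ in $W^{1,\infty}$. The function $h=g+2\partial_x(R_1R_2)$ satisfies $V_1=V_0+Jh$ and
\[
\cT(h,p)=-\big(2\partial_x(RV_0),\cO V_0\big).
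\]
Now use Lemma \ref{Linv} and \eqref{JX}.

For (iii), we have $\|Q(x,\cdot)\|_{L^2_\by}\lesssim\la x\ra^{-1/4}e^{-|x|}$ and $\|Q(x,\cdot)\|_{L^\infty_\by}\lesssim\la x\ra^{-(d-1)/2}e^{-|x|}$. Let $|\omega|\le1$, and let $z_j$ be the nearer of $z_1,z_2$ to $x$. These bounds, rescaled, give
\[
\|(R_1R_2)(x,\cdot)\|_{L^2_\by}\lesssim F\la x-z_j\ra^{-1/4}e^{-\operatorname{dist}(x,[z_2,z_1])}.
\]
Both claims follow in this case, since $|(R_1R_2)'|\lesssim\mu R_1R_2$. The first one extends to all $\omega$ by rotation.
\end{proof}

\subsection{The source of the radiation}
Define the function of $\by$
\begin{equation}\label{defG}
G=\bar g+\bar{\tilde g}-A_\by^{-1}\overline{xg'} .
\end{equation}
Let $\varphi_j,\psi_j,\bar Q_j$ be the translates of $\varphi,\psi,\bar Q$ by $\omega_j^0$, where $\omega_1^0=-\omega_2^0=\omega_0/2$. Let $\Pi$ be the orthogonal projection of $L^2(\R^{d-1})$ onto the span of the components of $\nabla\bar Q_2$. The reflection $S=1-2\Pi$ is an isometry which fixes $\varphi_2$. Finally, set
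\[
\Theta_b=\varphi_1-\varphi_2+b\cdot\nabla(\bar Q_1+\bar Q_2),\qquad b(z)=\frac{2q_0\omega_0}{q_1z}.
\]
Note that $|b(z)|+\|\Theta_{b(z)}\|_{L^2}\lesssim\rho$ on $\cP$.

\begin{propo}\label{PG}
Let $\Gamma\in\cP$ satisfy $F\lesssim\mu^2$ and $|\omega_j-\omega_j^0|\lesssim\mu$. Then, in $L^2_\by$,
\[
\overline{\cM_jp_j}=(-1)^{j+1}\gamma\varphi_2+O(\rho F),\qquad G=-\gamma\big(S\Theta_{b(z)}+sz\psi_2\big)+o(\rho F).
\]
\end{propo}

\begin{proof}
Terms of size $O(\mu F)$, $O^*(F^2)$ or $O^*(\mu\rho F)$ are $o(\rho F)$, and we call them negligible. Replacing $\bar R_j$ by $\bar Q_j$, or $\overline{\Lambda R_j}$ by $\varphi_j$, in a term of size $O(F)$ produces a negligible error.

We use the following remark. A quantity which is odd under $(\omega_1,\omega_2)\mapsto-(\omega_1,\omega_2)$, and which is $O^*(\alpha F)$ with its derivatives, is $O^*(\alpha\rho F)$. By uniqueness in Lemma \ref{Linv}, this applies to $p_j^\perp$, $(p_j^\perp)'$ and $\tilde p_j^\perp$.

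\emph{The coefficients $p_j^0$.} By \eqref{eq1}, $\cL V_1=2R_1R_2-I\cM p$. Pairing with $\nabla R_j$, and using \eqref{ker} and $\cO V_1=0$, we get
\begin{equation}\label{solv}
\la I\cM p,\nabla R_j\ra=\la R_{3-j},\nabla(R_j^2)\ra+O^*(F^2).
\end{equation}
When $\mu_1=\mu_2=0$, the scalar product on the right equals $(-1)^{j+1}q_0\gamma X/z$. The first component of \eqref{solv} thus gives
\begin{equation}\label{p0}
p_j^0\la\Lambda R_j,R_j\ra=\la R_{3-j},\partial_x(R_j^2)\ra+O^*(F^2),\qquad p_j^0=(-1)^{j+1}\gamma+O^*(\mu F).
\end{equation}
By Lemma \ref{Lprof} (i), these estimates can be differentiated in $z_1$ and $z_2$.

Since $R_j^2=(A+\mu_j)R_j$, we have
\[
\sum_j\la R_{3-j},\partial_x(R_j^2)\ra=2s\la R_2,\partial_xR_1\ra .
\]
Put $Q^X=Q(\cdot+X)$. The identity $A((x+z)Q^X)=(x+z)(Q^X)^2-2\partial_xQ^X$, paired with $Q$, and \eqref{Qshift} give $2\la Q^X,\partial_xQ\ra=zU+O(F)$. Therefore
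\begin{equation}\label{sum}
p_1^0+p_2^0=\frac{szU}{q_0}+O(\mu F)=sz\gamma+o(\rho F).
\end{equation}
For the last step, use \eqref{gam} if $|\omega_0|\le1$; otherwise both expressions are negligible.

\emph{The coefficients $p_j^\perp$.} Let $f_j=\overline{\cM_jp_j}$. Up to $O(Fe^{-3z/4})$, we have
\[
\la I\cM_2p_2,\nabla_\by R_1\ra=0,\qquad\la I\cM_1p_1,\nabla_\by R_2\ra=\la f_1,\nabla\bar R_2\ra .
\]
This error is negligible: either $\rho\ge1$, or $|\omega_0|\le1$ and $e^{-z}=O^*(\mu^2)$. By the remark on odd quantities, we may take $\mu_1=\mu_2=0$ on the right of the transverse components of \eqref{solv}. With \eqref{self} we obtain, up to negligible terms,
\[
f_1=p_1^0\varphi_1+\gamma b\cdot\nabla\bar Q_1,\qquad f_2=p_2^0\varphi_2-\gamma b\cdot\nabla\bar Q_2-2\Pi f_1,
\]
where $b=b(z)$. Together with \eqref{p0} and \eqref{sum}, this proves the first claim. Since $S\nabla\bar Q_2=-\nabla\bar Q_2$, it also gives
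\begin{equation}\label{gbar}
\bar g=-f_1-f_2=-\gamma S\Theta_b-sz\gamma\varphi_2+o(\rho F).
\end{equation}

\emph{The term $\bar{\tilde g}$.} By \eqref{eq2}, $V_1'-\partial_x\cL V_2+\cM\tilde p=0$. Since $\cO V_1=0$ on $\cP$, we have $\la V_1',R_j\ra=\mu_j\la V_1,\partial_xR_j\ra=0$. Pairing the equation with $R_j$ therefore gives $\tilde p_j^0=O^*(\mu F^2)$. As $\tilde p_j^\perp=O^*(\mu\rho F)$, the term $\bar{\tilde g}=-\overline{\cM\tilde p}$ is negligible.

\emph{The first moment.} If $|\omega_0|\ge\mu^{1/2}$, both $\overline{xg'}$ and $sz\gamma$ are $O^*(\mu F)=o(\rho F)$. Otherwise we use \eqref{eq1} to write
\[
-\overline{xg}=\sum_j(z_jf_j-p_j^1\bar R_j)-2\overline{RV_1}-2\overline{R_1R_2}.
\]
By Lemma \ref{Lprof} (ii)--(iii), $-\overline{xg'}=\sum_jz_jf_j'+O(\mu\ell^{3/4}F)$. By \eqref{p0} and the remark on odd quantities,
\[
f_j'=(-1)^{j+1}2s\,\partial_z\gamma\,\varphi_2+O^*(\mu^{3/2}F).
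\]
Thus, in both cases, \eqref{gam} gives $-\overline{xg'}=-2sz\gamma\varphi_2+o(\rho F)$. With \eqref{gbar} this proves the second claim.
\end{proof}

\section{Dynamics in the collision region}\label{S4}

From now on $\Gamma=\Gamma(t)$ is given by modulation. We set
\[
\Phi[f](t)=\int_{t_0}^te^{(t-t')\partial_xA}f(t')\,dt',\qquad W=\Phi[g+\tilde g],\qquad\epsilon=\eta-W .
\]
We apply Proposition \ref{Pen} with this $W$ and with $p+\tilde p$ in place of $p$. Let $t^*\in(t_0,t_1]$ be maximal such that, on $[t_0,t^*]$,
\begin{equation}\label{boot}
\Gamma\in\cP,\qquad U(X)\le2q_0\mu^2,\qquad|m|\le\mu^2\ell,\qquad\|\epsilon\|_{H^1}\le\mu^2 .
\end{equation}
For any smooth function $f$ of $\Gamma$, we then have $\dot f=f'+O(\mu^2\ell\,|\nabla_\Gamma f|)$.

\subsection{Estimates for the approximate solution}
Let $\delta_0$ be the Dirac mass at $x=0$. Define $\cH f=\int_{-\infty}^xf\,dx'-\bar f\,\mathbf 1_{x>0}$. Then $\cH$ has norm $O(\ell)$ on $\cY^0$, and
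\[
f=\bar f\delta_0+\partial_x\cH f,\qquad\overline{\cH f}=-\overline{xf}.
\]

Let $B\in L^2([t_0,t]\times\R^{d-1})$, extended by zero, and let $\widetilde B$ be its unitary Fourier transform in $(t,\by)$. The spatial Fourier transform of $\Phi[B\delta_0](t)$ is $e^{it\Omega}\widetilde B(\Omega,k)$, where $\Omega=\xi(1+\xi^2+|k|^2)$. The change of variable $\xi\mapsto\Omega$ gives
\begin{equation}\label{smooth}
\|\Phi[B\delta_0](t)\|_{H^1}^2=\int\frac{1+\xi^2+|k|^2}{1+3\xi^2+|k|^2}\,|\widetilde B(\Omega,k)|^2\,d\Omega\,dk .
\end{equation}
The weight lies between $1-2\min(1,\Omega^2)$ and $1$.

\begin{lemm}\label{LW}
On $[t_0,t^*]$, we have
\begin{gather}
W-V_1-V_2=O^*(\mu^4)\quad\text{in }\cZ,\label{Wloc}\\
W=\Phi[G\delta_0]-A^{-1}\cH g+O^*(\mu^3)\quad\text{in }H^1,\qquad\|\cH g\|_{L^2}\lesssim\ell^{1/2}F,\label{Wglob}\\
\|\partial_tW\|_{L^2}=O^*(\mu^2),\qquad\mathsf e=O^*(\mu^4+\mu^2\|W\|_{H^1}).\label{Werr}
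\end{gather}
\end{lemm}

\begin{proof}
By \eqref{eq1} and \eqref{eq2}, the function $\mathcal R=W-V_1-V_2$ satisfies
\[
(\partial_t-\partial_xA)\mathcal R=V_1'-\dot V_1-\dot V_2=O^*(\mu^4)\quad\text{in }\cZ,
\]
and $\mathcal R(t_0)=O^*(\mu^{10})$. After conjugation by $e^{x/\ell}$, the symbol of $\partial_xA$ has real part
\[
-\ell^{-1}(1+3\xi^2+|k|^2-\ell^{-2})\le-\frac1{2\ell}.
\]
This proves \eqref{Wloc}. The equation then gives the same bound for $\partial_t\mathcal R$.

Next, $\|\Phi[f]\|_{H^n}\le\int\|f\|_{H^n}\,dt$ and $t_1-t_0=O^*(\mu^{-1})$. We also have
\begin{equation}\label{ibp}
\Phi[\partial_xh]=-A^{-1}h+e^{(t-t_0)\partial_xA}A^{-1}h(t_0)+\Phi[A^{-1}\dot h].
\end{equation}
Taking $h=\cH g$, and using $\dot g=g'+O^*(\mu^4)$, we find
\[
W=\Phi[\bar g\delta_0]-A^{-1}\cH g+\Phi[f]+O^*(\mu^3),\qquad f=\tilde g+A^{-1}\cH g' .
\]
In $\cY^0$ we have $f=O^*(\mu^3)$ and $\dot f=O^*(\mu^4)$. So \eqref{ibp} with $h=\cH f$ gives $\Phi[f]=\Phi[\bar f\delta_0]+O^*(\mu^3)$. Since $\bar g+\bar f=G$, the first part of \eqref{Wglob} follows.

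By \eqref{eq1}, $\cH g=-2R_1R_2-2RV_1-\cH\cM p$. Lemma \ref{Lprof} then yields, in $L^2$,
\begin{equation}\label{plateau}
\cH g=\sum_j\overline{\cM_jp_j}\,(\mathbf 1_{x>0}-\mathbf 1_{x>z_j})+O(\ell^{1/4}F).
\end{equation}
This gives the second part of \eqref{Wglob}.

Finally, \eqref{ibp} with $h=g+\tilde g$ shows that $\partial_xW=O^*(\mu^2)$ in every $H^n$. The same then holds for $\partial_tW=\partial_xAW+g+\tilde g$. By \eqref{eq1} and \eqref{eq2},
\[
E=2\partial_x(R\mathcal R)+2W\partial_xW,\qquad\cO W=\cO\mathcal R,
\]
and \eqref{Werr} follows.
\end{proof}

\subsection{Closing the bootstrap}

\begin{propo}\label{Pboot}
We have $t^*=t_1$. On $[t_0,t_1]$,
\begin{gather}
\|\epsilon\|_{H^1}=O^*\big(\mu^3+\mu\sup\|W\|_{H^1}\big),\qquad|m|\lesssim F+O^*(\mu^{5/2}),\label{epsb}\\
\dot s=\gamma+O^*(\mu^3),\qquad\mu_1+\mu_2=O^*(\mu^2),\qquad q_0s^2+U(X)=q_0\mu^2+O^*(\mu^3).\label{ode}
\end{gather}
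Moreover, $\int_{t_0}^{t_1}F\,dt\lesssim\mu$ and $|\omega_j-\omega_j^0|\lesssim\mu$. At time $t_1$,
\begin{equation}\label{exit}
z_1\ge K\ell/3,\qquad z_2\le-K\ell/3,\qquad|\mu_1-\mu|+|\mu_2+\mu|=O^*(\mu^2).
\end{equation}
\end{propo}

\begin{proof}
Since $G=O^*(\mu^2)$ in $L^2_\by$, \eqref{smooth} and \eqref{Wglob} give $\|W\|_{H^1}=O^*(\mu^{3/2})$. Hence $\mathsf a\lesssim\mu/\ell$ and $\int\mathsf a\,dt\lesssim1$. Proposition \ref{Pen}, \eqref{t0}, \eqref{Werr} and Lemma \ref{Lprof} give \eqref{epsb}. In particular $\|\epsilon\|_{H^1}=O^*(\mu^{5/2})$, so the last two bounds in \eqref{boot} are improved.

As $\|\eta\|_{H^1}=O^*(\mu^{3/2})$, Lemma \ref{Lmod} gives $\dot\mu_j=(-1)^{j+1}\gamma+O^*(\mu^3)$. Also $\dot z=2s+O^*(\mu^2)$ and $\dot\omega=O^*(\mu^2)$. Therefore $\frac d{dt}(q_0s^2+U)=O^*(\mu^4)$, and \eqref{ode} follows by integration.

This improves the bound on $U$. It also gives $|\mu_j|\le(1+o(1))\mu$, and so $|X_j|\le4K\ell$. The bound on $U$ forces $r\ge2\ell-O(\ln\ell)$, while $|\omega-\omega_0|=O^*(\mu)$. Hence $z\ge r-|\omega|\ge\frac34\delta\ell$. All of \eqref{boot} is strictly improved, so $t^*=t_1$.

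Integrating $\dot s$ and using \eqref{gam}, we get $\int F\,dt\lesssim\mu$. Then \eqref{epsb} gives the bound on $\omega_j$.

When $|s|\le0.9\mu$, \eqref{gam} and \eqref{ode} give $\dot s\gtrsim\mu^2$. Thus $s$ crosses this zone only upwards, and in a time $O(1/\mu)$. Before the crossing, $\dot z\le-1.7\mu$. Since $z(t_0)=2K\ell+o(1)$ and $z>0$, this first phase lasts at most $1.2K\ell/\mu$. After the crossing, $\dot z\ge1.7\mu$ during a time at least $0.7K\ell/\mu$. So $z(t_1)\ge K\ell$ and $s(t_1)>0$. Estimate \eqref{exit} now follows from \eqref{ode} and from $z_1+z_2=O^*(\mu)$.
\end{proof}

\subsection{Size of the radiation}

\begin{propo}\label{Psize}
We have
\begin{gather*}
\|\eta(t_1)\|_{H^1}=(1+o(1))D,\qquad\int R\eta^2(t_1)=o(D^2),\\
\sup_{[t_0,t_1]}\|\eta\|_{H^1}\asymp D+\mu^2\ell^{1/2},\qquad\min_{[t_0,t_1]}z=(2\cos\vartheta+o(1))\ell .
\end{gather*}
\end{propo}

\begin{proof}
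At the times where $F\ge\mu^2/\ell$, we have $r=2\ell+O(\ln\ell)$, and hence $z=(2\cos\vartheta+o(1))\ell$. These times include the one at which $s=0$, and $r$ is larger at the remaining times. This proves the claim on $\min z$.

The remaining times contribute only $O(\mu^3/\ell)$ to $\int F^2dt$, which is $O(\mu^3)$ in total. Let $\gamma_0=\cos\vartheta\,(\mu^2-s^2)$. By \eqref{gam} and \eqref{ode}, both $\gamma-\gamma_0$ and $\dot s-\gamma_0$ are $o(\mu^{3/2})$ in $L^2(t_0,t_1)$. Proposition \ref{PG} therefore gives
\[
\|G-G_0\|_{L^2_{t,\by}}=o(D),\qquad G_0=-\gamma_0\big(S\Theta_{b_0}+2\ell s\psi_2\big),\qquad b_0=b(2\ell\cos\vartheta).
\]
We have dropped a factor $\cos\vartheta$ in the term containing $\psi_2$. This is allowed because $\cos\vartheta=1+o(1)$ if $|\omega_0|\le1$, and this term contributes $o(D)$ otherwise.

We claim that
\[
\|\Theta_{b_0}\|_{L^2}^2=\|\varphi_1-\varphi_2\|_{L^2}^2+8q_0^2q_1^{-1}\tan^2\vartheta+o(\rho^2).
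\]
Indeed, $|b_0|=2q_0q_1^{-1}\tan\vartheta$, which is $o(\rho)$ if $|\omega_0|\le\sqrt\ell$. If $|\omega_0|>\sqrt\ell$, functions centered at different points are asymptotically orthogonal, and $\varphi_j\perp\nabla\bar Q_j$.

Now replace one factor $\gamma_0$ by $\dot s$ in $\|G_0\|^2$. This gives
\[
\|G_0\|_{L^2_{t,\by}}^2=\cos\vartheta\int_{-\mu}^\mu(\mu^2-s^2)\|S\Theta_{b_0}+2\ell s\psi_2\|_{L^2}^2\,ds+o(D^2)=(1+o(1))D^2 .
\]
Here the cross term is odd in $s$, and we used $\int(\mu^2-s^2)\,ds=\frac43\mu^3$ and $\int s^2(\mu^2-s^2)\,ds=\frac4{15}\mu^5$.

Moreover $\|\partial_tG_0\|_{L^2_{t,\by}}\lesssim\mu D$, and $G_0=O^*(\mu^3\rho)$ at $t_0$ and $t_1$. Integrating by parts in time, we get $\int\min(1,\Omega^2)|\widetilde G_0|^2=o(D^2)$. By \eqref{smooth},
\[
\|\Phi[G\delta_0](t_1)\|_{H^1}=(1+o(1))D,\qquad\sup_t\|\Phi[G\delta_0]\|_{H^1}\lesssim D .
\]
Then \eqref{Wglob} and \eqref{epsb} give $\|\epsilon\|_{H^1}=o(D)$ and the upper bound on $\sup\|\eta\|_{H^1}$. Since $F(t_1)\le\mu^{10}$, the first two claims follow from \eqref{Wglob} and \eqref{Wloc}.

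It remains to show that $\sup\|\eta\|_{H^1}\gtrsim\mu^2\ell^{1/2}$. If $|\omega_0|\ge\mu^{1/4}$, this follows from the first claim. Otherwise, consider the time at which $s=0$, so that $\gamma\asymp\mu^2$. By \eqref{plateau} and Proposition \ref{PG},
\[
\cH g=\gamma\varphi_2\mathbf 1_{z_2<x<z_1}+o(\mu^2\ell^{1/2})\quad\text{in }L^2 .
\]
Testing against a smoothed version of the main term gives $\|A^{-1}\cH g\|_{H^1}\gtrsim\mu^2\ell^{1/2}$. Thus $\sup\|\eta\|_{H^1}\ge c\mu^2\ell^{1/2}-CD$. Together with $\sup\|\eta\|_{H^1}\ge D/2$, this concludes the proof.
\end{proof}

\section{Dynamics of the two-wave structure}\label{S5}

For a smooth solution $u$ of \eqref{ZK} and a bounded weight $\Psi=\Psi(x-ct)$, integrations by parts give the classical identities
\begin{align}
\frac d{dt}\int u^2\Psi&=-\int\Big(3u_x^2+|\nabla_\by u|^2+cu^2-\frac43u^3\Big)\Psi'+\int u^2\Psi''',\label{K1}\\
\frac d{dt}\int\Big(|\nabla u|^2-\frac23u^3\Big)\Psi&=-\int\Big((\Delta u+u^2)^2+2|\nabla u_x|^2+c|\nabla u|^2\notag\\
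&\qquad\qquad-\frac{2c}3u^3-4uu_x^2\Big)\Psi'+\int u_x^2\Psi'''.\label{K2}
\end{align}
For $v$ and a weight $\Psi(x)$, they hold with $c=1$. The weights $\Psi=(1+e^{\pm\sigma x})^{-1}$ satisfy $|\Psi''|\le\sigma|\Psi'|$ and $|\Psi'''|\le\sigma^2|\Psi'|$. For them, the embedding $H^1\subset L^4$ gives
\begin{equation}\label{cub}
\int|f|\,h^2|\Psi'|\lesssim\|f\|_{L^2}\int(|\nabla h|^2+h^2)|\Psi'| .
\end{equation}

\subsection{Proof of Theorem \ref{T1}}
Let $\nu_1=\mu_1-\mu$ and $\nu_2=-\mu_2-\mu$. We work on the maximal interval starting at $t_1$ on which
\begin{equation}\label{boot2}
\|\eta\|_{H^1}\le\mu^{5/4},\qquad|\nu_1|+|\nu_2|\le\mu^{3/2},\qquad z\ge K\ell/2 .
\end{equation}
By Lemma \ref{Lmod} and \eqref{exit}, $\min(z_1,-z_2)\ge K\ell/3+\mu(t-t_1)/2$ on this interval.

\emph{Monotonicity.} Take $\Psi=(1+e^{-x/4})^{-1}$ and
\[
M_+=\int v^2\Psi,\qquad\mathcal E_+=\int\Big(|\nabla v|^2+\frac12v^2-\frac23v^3\Big)\Psi .
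\]
In the cubic terms of \eqref{K1} and \eqref{K2}, write one factor $v$ as $R+\eta$. The contribution of $\eta$ is absorbed thanks to \eqref{cub}. Hence $\dot M_+$ and $\dot{\mathcal E}_+$ are at most $C\|R\Psi'\|_{L^\infty}$, whose time integral is $O(\mu^{10})$.

Since $\eta\perp R_1$, up to $O(\|\eta\|_{H^1}^2+\mu^{10})$ we have
\[
M_+=M(Q_{1+\mu_1}),\qquad\mathcal E_+=\big(\mathcal E+\tfrac12M\big)(Q_{1+\mu_1}).
\]
Now $\partial_c\mathcal E(Q_c)=-c\,\partial_cM(Q_c)$, and $\partial_cM(Q_c)=2q_0$ at $c=1$. So the first expression is increasing in $\mu_1$ and the second is decreasing. We deduce that
\begin{equation}\label{nu}
|\nu_1(t)-\nu_1(t_1)|\lesssim\|\eta(t)\|_{H^1}^2+D^2 .
\end{equation}

\emph{Conservation laws.} Compare $M(v)$ with its value at $-\infty$. This gives
\[
\nu_2=(1+O(\mu))\nu_1+O(\|\eta\|_{L^2}^2+\mu^{10}).
\]
Do the same with $(\mathcal E+M)(v)$, using $\partial_c(\mathcal E+M)(Q_c)=(1-c)\partial_cM(Q_c)$. This gives
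\begin{equation}\label{cons}
\la\cL\eta,\eta\ra=(4q_0+o(1))\mu\nu_1+o(\|\eta\|_{H^1}^2)+O(\mu^{10}).
\end{equation}
At $t=t_1$, Proposition \ref{Psize} yields $4q_0\mu\nu_1(t_1)=(1+o(1))D^2$. By coercivity, $\la\cL\eta,\eta\ra\asymp\|\eta\|_{H^1}^2$. Inserting \eqref{nu} into \eqref{cons}, we obtain
\begin{equation}\label{final}
\|\eta(t)\|_{H^1}^2\asymp\la\cL\eta,\eta\ra=(1+o(1))D^2,\qquad\nu_j(t)=(1+o(1))\frac{D^2}{4q_0\mu}.
\end{equation}
Since $D\lesssim\mu^{3/2}$, this strictly improves \eqref{boot2}. So \eqref{final} holds for all $t\ge t_1$. Part (i) follows from \eqref{final}, \eqref{t0}, Lemma \ref{Lmod} and Propositions \ref{Pboot} and \ref{Psize}.

\emph{Convergence.} We use \cite[Theorem 1.1]{PV2} in the following form. There exist $k_0,K_0>0$ with this property. Suppose that, at some time, a solution of \eqref{sym} is at distance less than $k_0\sigma$ in $H^1$ from a sum $R_1+R_2$ with
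\[
|\mu_j|<\tfrac12,\qquad0<\sigma=\mu_1-\mu_2<\tfrac12,\qquad z>K_0|\ln\sigma| .
\]
Then it remains close to a sum of two modulated waves, whose sizes converge and whose distance tends to infinity. The remainder tends to $0$ in $H^1(x>-\frac{99}{100}t)$.

This applies at time $t_1$, provided $K$ was chosen large enough. The image of that remainder by $\cO$ tends to $0$, so the corresponding parameters differ from $\Gamma(t)$ by a quantity tending to $0$. Hence $\mu_j(t)$ converges and $\eta(t)\to0$ in the same region. In particular $\int R\eta^2\to0$, and (ii) follows from \eqref{final}. \qed

\begin{rema}
The result of \cite{PV2} rests on spectral properties that were checked numerically in \cite{CMPS,FHRY}. We use it only in the last step. Estimate \eqref{final} and Theorem \ref{T2} do not depend on it.
\end{rema}

\subsection{Proof of Proposition \ref{Pcross}}
Starting from \eqref{t0}, we bootstrap on $[t_0,t_1]$ the bounds
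\[
\|\eta\|_{H^1}+\sum_j|\mu_j-\mu_j^0|\le\mu^{1+\delta/2},\qquad|X_j-X_j^0|\le1 .
\]
They imply $r\ge(2+\delta)\ell-2$, and hence $\iota\lesssim\mu^{2+3\delta/4}$. Proposition \ref{Pen}, with $W=0$, $p=0$ and $\mathsf a\lesssim\mu/\ell$, gives $\|\eta\|_{H^1}\lesssim\ell\mu^{1+3\delta/4}$. Lemma \ref{Lmod} gives $|\dot\mu_j|\lesssim\mu^{2+3\delta/4}$ and $|\dot X_j-\dot X_j^0|\lesssim\mu^{1+\delta/2}$. After integration, all the bounds are strictly improved. Finally $z(t_1)\le-2K\ell+2<0$. \qed

\section{Inelasticity for arbitrary speeds}\label{S6}

By scaling and translation, we may assume that $c_2=1$, $Y_2=0$ and $c_1=\kappa^2$ with $0<\kappa<1$. We set
\[
\kappa'=\sqrt{1-\kappa^2},\qquad\lambda=\kappa\kappa'^2,\qquad\widehat f(\zeta)=\int f(\bx)e^{-\zeta\cdot\bx}\,d\bx\quad(\zeta\in\mathbb C^d).
\]
For $k\in\R^{d-1}$, let $P(a,k)=a(1+|k|^2-a^2)$. When $|k|$ is large, $a_k$ denotes the smallest positive root of $P(\cdot,k)=\lambda$. Then $P(\cdot,k)$ is increasing on $[0,a_k]$, and $a_k\to0$ as $|k|\to\infty$.

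\subsection{The scattering amplitude does not vanish}

\begin{lemm}\label{Lscat}
Let $w\in H^1$ and $f=Q(w+e^{\kappa x})$ satisfy $\lambda w-\partial_xAw+2\partial_xf=0$. Then $\widehat f(a_k,ik)$ cannot vanish for all large $|k|$.
\end{lemm}

\begin{proof}
Suppose that it does. Averaging $w$ with its reflection, we may assume that $w$ is even in $y_1$.

\emph{Transverse decay.} The Fourier transform of $w$ is that of $2f$ divided by $1+\xi^2+k\cdot k+i\lambda/\xi$. If $k_1$ is replaced by $k_1+i\beta$, the real part of this denominator is at least $1-\beta^2$. Moreover $e^{\beta y_1}f\in L^2$ for $|\beta|<\kappa'$. By the Paley--Wiener theorem, $e^{\beta y_1}w\in L^2$ for $|\beta|<\kappa'$.

We restrict $\zeta$ to $(a,b)$ if $d=2$, and to $(a,b,0)$ if $d=3$. The function
\[
\Upsilon(a,b)=\big(1-(a-\kappa)^2-b^2\big)\widehat{Qw}(a,b)+\widehat{Q^2}(a-\kappa,b)
\]
is even in $b$ and holomorphic in the tube
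\begin{equation}\label{tube}
0<\re a<\kappa,\qquad|\re b|<\kappa'+\sqrt{1-(\re a)^2},\qquad(\re a-\kappa)^2+(\re b)^2<4 .
\end{equation}
Since $AQ=Q^2$, it equals $(1-(a-\kappa)^2-b^2)\widehat f(a,b)$ for small $a>0$ and purely imaginary $b$.

Let $B(a)=1-a^2-\lambda/a$, so that $B(a_k)=-|k|^2$. By evenness, $a\mapsto\Upsilon(a,\sqrt{B(a)})$ is holomorphic wherever \eqref{tube} holds. By assumption, it vanishes for all small $a>0$.

\emph{The resonance.} We have $(a-\kappa)^2+B(a)=1$ if and only if
\[
2a^2-\kappa a+\kappa'^2=0 .
\]
We claim that some root $a_*$ can be joined to the small positive reals by a path along which \eqref{tube} holds.

On the segment $0<a\le\kappa/4$, $B(a)$ is real and less than $1-a^2$, so \eqref{tube} holds. If $\kappa^2\ge8/9$, the smaller root lies on this segment, and the claim is proved.

If $\kappa^2<8/9$, there is a root $a_*$ with $\re a_*=\kappa/4$ and $|a_*|^2=\kappa'^2/2$. We follow the vertical segment from $\kappa/4$ to $a_*$. The function $h(Z)=(\re\sqrt Z)^2=\frac12(|Z|+\re Z)$ is subadditive. On that segment,
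\[
h(-a^2)=(\operatorname{Im}a)^2\le\frac{\kappa'^2}2,\qquad h\Big(-\frac\lambda a\Big)=\frac\lambda2\Big(\frac1{|a|}-\frac\kappa{4|a|^2}\Big)\le\frac\lambda{2\kappa}=\frac{\kappa'^2}2 .
\]
So $(\re b)^2\le1+\kappa'^2$ when $b^2=B(a)$. Since $\kappa'>1/3$, we have
\[
1+\kappa'^2<\big(\kappa'+\sqrt{1-\kappa^2/16}\big)^2,\qquad(3\kappa/4)^2+1+\kappa'^2<4 .
\]
Thus \eqref{tube} holds, and the claim is proved.

\emph{Conclusion.} By analytic continuation, $\widehat{Q^2}(a_*-\kappa,b_*)=0$, where $b_*^2=B(a_*)$. Write $(a_*-\kappa,b_*)=(\cos\tau,\sin\tau)$ with $\tau\in\mathbb C$. The last condition in \eqref{tube} means that $\cosh(\operatorname{Im}\tau)<2$. In this strip, $\tau\mapsto\widehat{Q^2}(\cos\tau,\sin\tau)$ is holomorphic. It is constant on the real line because $Q$ is radial. It therefore equals $\int Q^2e^{-x}>0$ throughout the strip, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{T2} (i)}
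The function $v(t,\bx)=u(t,\bx+t\be)$ solves \eqref{sym}. In this subsection we set
\[
R_1=Q_{\kappa^2}(\cdot-Y_1+\kappa'^2t\be),\qquad\epsilon=v-Q-R_1,\qquad\theta(t)=R_1(t,0).
\]
As $t\to-\infty$, we have $\theta(t)\sim C|t|^{-(d-1)/2}e^{\lambda t}$ and $R_1/\theta\to e^{\kappa x}$ pointwise. By \eqref{Qshift}, $R_1/\theta\lesssim\la\bx\ra e^{\kappa|\bx|}$. The equation for $\epsilon$ is
\begin{equation}\label{epseq}
\partial_t\epsilon-\partial_xA\epsilon+\partial_x\Sigma=0,\qquad\Sigma=2Q(\epsilon+R_1)+2R_1\epsilon+\epsilon^2 .
\end{equation}
Assume that $\int v^2(t_*)e^{-\sigma x}<\infty$ for some $t_*$ and some $\sigma>0$. We may take $\sigma<\kappa$. By Proposition \ref{Pin} after rescaling, $\|\epsilon(t)\|_{H^1}\lesssim\theta(t)$ for all $t\le t_*$.

\emph{Weighted bounds.} By \cite{Val}, $v$ is bounded on $(-\infty,t_*]\times\R^d$. For the decreasing weights $\Psi_n=(e^{\sigma x}+1/n)^{-1}$, identity \eqref{K1} gives $\frac d{dt}\int v^2\Psi_n\ge-C\int v^2\Psi_n$, uniformly in $n$. Hence $\int\epsilon^2(t)e^{-\sigma x}\lesssim e^{C|t|}$ for $t\le t_*$. By H\"older's inequality, there is $0<\alpha_0<\min(\sigma/3,1-\kappa)$ such that
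\begin{equation}\label{wt}
\int\epsilon^2(t)e^{-\alpha x}\lesssim e^{3\lambda t/2}\qquad\text{for }0\le\alpha\le3\alpha_0,\ t\le t_* .
\end{equation}
For $0<\re a<\alpha_0$, locally uniformly in $a$, it follows that $\|e^{-ax}\epsilon\|_{L^1_xL^2_\by}\lesssim e^{3\lambda t/4}$ and that
\begin{equation}\label{Sig}
|\widehat\Sigma(t,a,ik)|\lesssim\theta(t),\qquad\theta(t)^{-1}\int|2R_1\epsilon+\epsilon^2|\,|e^{-ax}|\to0\quad\text{as }t\to-\infty .
\end{equation}

\emph{An integral identity.} By \eqref{epseq}, $\partial_t\widehat\epsilon=P\widehat\epsilon-a\widehat\Sigma$ at the point $(a,ik)$, with $P=P(a,k)$. Fix $a\in(0,\alpha_0)$ and integrate from $-\infty$. For almost every $k$ such that $P<3\lambda/4$, we get
\begin{equation}\label{duh}
e^{-Pt_*}\widehat\epsilon(t_*,a,ik)=-a\int_{-\infty}^{t_*}e^{-Pt}\widehat\Sigma(t,a,ik)\,dt .
\end{equation}
For almost every $k$, the left side is holomorphic in the strip $0<\re a<\alpha_0$, by \eqref{wt} and Fubini's theorem. By \eqref{Sig}, the right side is holomorphic in the part of this strip where $\re P<\lambda$. Using \eqref{duh} for small rational $a$ and analytic continuation, we conclude that for almost every large $k$, it holds for all $a\in(0,a_k)$. Moreover, its left side stays bounded as $a\to a_k$.

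\emph{Averaging in time.} Since $(d-1)/2\le1$,
\[
Z(\nu):=\int_{-\infty}^{t_*}e^{-\nu t}\theta(t)\,dt\to\infty\qquad\text{as }\nu\uparrow\lambda .
\]
So the probability measures $\pi_\nu=Z(\nu)^{-1}e^{-\nu t}\theta(t)\,dt$ on $(-\infty,t_*]$ escape to $-\infty$. The functions $w_\nu=\int(\epsilon/\theta)\,d\pi_\nu$ are bounded in $H^1$. Let $w$ be their weak limit along a sequence $\nu_n\uparrow\lambda$, and put $f=Q(w+e^{\kappa x})$.

Multiply \eqref{epseq} by $e^{-\nu_nt}/Z(\nu_n)$, integrate over $(-\infty,t_*]$ and pass to the limit. We get $\lambda w-\partial_xAw+2\partial_xf=0$ in the sense of distributions.

Next, in \eqref{duh} choose $a\in(0,a_k)$ with $P(a,k)=\nu_n$, and divide by $Z(\nu_n)$. The left side tends to $0$. By \eqref{Sig}, the right side tends to $-2a_k\widehat f(a_k,ik)$. Thus $\widehat f(a_k,ik)=0$ for almost every large $k$, and for every large $k$ by continuity. This contradicts Lemma \ref{Lscat}. \qed

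\subsection{Proof of Theorem \ref{T2} (ii)}
Assume that $\|u(t)\|_{L^2(x<\beta t)}\to0$ as $t\to+\infty$. Take $\sigma^2=\beta/4$, $x_0>0$, and the decreasing weight
\[
\Psi=\big(1+e^{\sigma(x-\beta t/2+x_0)}\big)^{-1}.
\]
We use \eqref{K1} with $c=\beta/2$. By \eqref{cub}, the cubic term in the region $x<\beta t$ is absorbed for $t\ge t_*$, where $t_*>0$ does not depend on $x_0$. In the region $x>\beta t$ we have $|\Psi'|\lesssim e^{-\sigma(x_0+\beta t/2)}$, and $u$ is bounded in $H^1$ by the conservation laws. Hence
\[
\frac d{dt}\int u^2\Psi\ge-Ce^{-\sigma(x_0+\beta t/2)}\qquad\text{for }t\ge t_* .
\]
Our assumption gives $\int u^2\Psi\to0$ as $t\to+\infty$. Therefore $\int u^2\Psi\le Ce^{-\sigma x_0}$ at time $t_*$. Multiplying by $e^{\sigma x_0}$ and letting $x_0\to\infty$, we find $\int u^2(t_*)e^{-\sigma x}<\infty$. This contradicts (i). \qed

\end{document}
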